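# Critical exponents of the topological quantum phase transition in bond-alternating spin-1/2 Heisenberg chains

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the transition between the two string-ordered phases of the antiferromagnetic spin-1/2 Heisenberg chain with alternating bonds. As the alternation $\delta$ tends to zero, we prove that the nonvanishing string order equals $\delta^{1/6+o(1)}$, so that $\beta=1/12$. We also prove that the excitation gap and the magnetization at a weakly bound end both equal $\delta^{2/3+o(1)}$. The only exponents taken as input are three that were recently established for the critical four-state Potts model on the square lattice. An exact identity transfers them to the uniform chain. A concentration estimate and a sum rule for the edge spin then control the alternating chain.

## I. Introduction

Two gapped phases of a quantum many-body system can have the same symmetry and still be separated by a phase transition. No local order parameter in Landau's sense then tells them apart. In spin chains its role passes to the nonlocal string order of den Nijs and Rommelse [1] and Tasaki [2], first used to describe the Haldane phase [3].

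A basic example in which two string-ordered phases meet is the spin-1/2 Heisenberg chain with bond alternation $\delta$. Hida [4] introduced its string order and proposed the scaling $\delta^{1/6}$. Wang, Li and Cho [5] computed both string orders from infinite matrix product states and fitted the law $\delta^{2\beta}$ with $\beta=1/12$. Field theory predicts the gap exponent $2/3$ [6] and places the transition in the four-state Potts class, with logarithmic corrections [7,8]. The predicted surface exponent of that class is $2/3$ [9]. The logarithms make numerical work delicate: density-matrix renormalization group data for the gap are well fitted by the exponent $0.73$ [10].

The published rigorous results on these phases are qualitative. Aizenman and Nachtergaele [11] expressed the string order through percolation in a continuous-time random-cluster model. Duminil-Copin, Li and Manolescu [12] located the critical point of that model and proved continuity of the transition. Recently, Chen *et al.* [13] obtained the exponents of the four-state Potts model on the square lattice, using the Gaussian free field limit of Ref. [14] and the scaling relations of Ref. [15]. Their theorem does not cover the chain. Those scaling relations are proved for the square lattice, and the Yang–Baxter relation that links the two models holds only at criticality.

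In this paper, we prove the predicted exponents of the string order, the gap and the edge magnetization for the quantum chain itself. We know of no published proof of any of the three. The main difficulty is to show that order has already set in at the length $\delta^{-2/3}$. We obtain this from an exact sum rule, which relates the spin at a weak end to the staggered moment of the whole edge state.

Section II states the result and recalls the loop representation. Section III treats the uniform chain, and Sec. IV shows that weak alternation has little effect below the length $\delta^{-2/3}$. The sum rule and the edge spin are the subject of Sec. V. The string order follows in Sec. VI and the gap in Sec. VII. We conclude in Sec. VIII.

## II. Alternating Heisenberg chain and loop representation

The Hamiltonian is

$$H=\sum_j J_j\,\vec S_j\cdot\vec S_{j+1},\tag{1}$$

with $J_j=J$ for odd $j$ and $J_j=J'$ for even $j$. A shift by one site exchanges the couplings, so we take $J\ge J'>0$. We choose units in which $J=e^{s}$ and $J'=e^{-s}$. Then $\delta=(J-J')/(J+J')=\tanh s$.

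The *even chain* has sites $-2n+1,\dots,2n$ and ends in two strong bonds. Let $\Psi$ be its ground state, $E_0$ its energy and $\gamma_n$ the gap above it. The infinite chain is the limit $n\to\infty$, and its odd string order is

$$O_{\rm odd}=\lim_{j-i\to\infty}\Big\langle\exp\Big(\mathrm i\pi\sum_{k=2i+1}^{2j}S^z_k\Big)\Big\rangle .\tag{2}$$

For $O_{\rm even}$ the sum runs from $2i$ to $2j-1$. Since $e^{\mathrm i\pi S^z}=2\mathrm iS^z$, these are the order parameters of Ref. [5].

The *odd chain* has sites $0,\dots,2n$, so its left end bond is weak. We take its ground state with total $S^z=1/2$ and set $m_{\rm edge}=\lim_n\langle S_0^z\rangle$.

**Theorem.** *For $J>J'$ one has $O_{\rm odd}>0=O_{\rm even}$, and both orders vanish at $J=J'$. As $\delta\downarrow0$,*

$$O_{\rm odd}=\delta^{1/6+o(1)},\qquad m_{\rm edge}=\delta^{2/3+o(1)},\tag{3}$$

*and both $\inf_n\gamma_n$ and $\limsup_n\gamma_n$ equal $\delta^{2/3+o(1)}$.*

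The first sentence also follows from Refs. [11,12]. The new content is the three asymptotic laws.

*Loops.* We use the representation of Refs. [11,16]. Draw a vertical imaginary-time line through each site, and call the vertical line through the bond $(j,j+1)$ *column* $j$. Place bridges on column $j$ by a Poisson process of rate $J_j/2$. Following the site lines and turning back across each bridge produces loops, and a configuration receives the weight $2^{\#\text{loops}}$.

Give each loop an independent random sign. Let $S_j^z(t)$ be $(-1)^j/2$ times the sign of the loop through site $j$ at time $t$. These spins form a reversible Markov process that reproduces the ground-state correlations of $S^z$ in imaginary time.

Call the even columns *primal* and the odd ones *dual*. A bridge cuts its own column and joins the two neighboring columns. The loops are then the boundaries between primal and dual clusters.

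The resulting measure $\phi_s$ is the continuous-time random-cluster measure with $q=4$, self-dual at $s=0$. It satisfies the Fortuin–Kasteleyn–Ginibre (FKG) inequality and the domain Markov property. It increases with $s$ and with the boundary condition, which ranges from free ($\phi^0$) to wired ($\phi^1$).

The two columns just outside an open chain carry no bridges. Such a column is a *wired wall* if it is primal and a *free wall* if it is dual. The even chain has two wired walls.

The odd chain has a free wall on the left and a wired wall on the right. One infinite *strand* separates their clusters. If $p_j$ is the probability that the strand passes through site $j$ at time 0, then

$$\langle S_j^z\rangle=\tfrac12(-1)^jp_j .\tag{4}$$

*Crossing estimates.* Write $\Lambda_r=[-r,r]^2$, and let $c,C$ denote positive constants. At $s=0$ the model has the strong Russo–Seymour–Welsh property (Ref. [12], Theorem 1.5 and Sec. 5). That is, a rectangle of fixed shape has a primal crossing in a given direction with probability at least $c$, whatever the configuration beyond a distance proportional to its size. The same is true for dual crossings. We use four standard consequences.

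**(R1) Tubes.** By FKG, a primal path follows any tube of fixed shape with probability at least $c$. Suppose now that part of the tube has been explored, and that the component in which we seek the path borders the explored set only along a bounded number of primal paths or wired walls. Then the path runs up to the explored set with probability at least $c$. Indeed, wired boundaries favor primal paths, and each missing wiring between the pieces costs a factor of at most $q$.

**(R2) Mixing.** Let an event $E$ depend on a rectangle, and let $\zeta\le\zeta'$ be boundary conditions on a proportionally larger one. Then $\phi^{\zeta'}(E)\ge c\,\phi^\zeta(E)$. To see this, couple the measures monotonically from the outside, up to the outermost primal circuit of the lower configuration. Both are wired inside this circuit, which exists with probability at least $c$ even given $E$. Dual circuits give the reverse inequality, as do dual half-circuits next to a free wall.

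**(R3) Number of arcs.** The number of disjoint loop arcs crossing a rectangle of fixed shape has an exponential tail. Explore the arcs in order. Every second one turns its primal side to the unexplored region, and a primal path from it to the far side prevents further arcs. The sides of the rectangle may be wired walls.

**(R4) Narrow rectangles.** A dual path runs the length of a $w\times\ell$ rectangle with probability at most $Ce^{-c\ell/w}$, because transverse primal paths block it. The long sides may be wired walls.

At $s=0$ these statements also hold with primal and dual exchanged. Both versions hold for the critical square-lattice model [17]. For $s>0$, the statements that use only primal tubes remain valid at every scale by monotonicity.

## III. Uniform chain and square-lattice exponents

Consider the critical $q=4$ random-cluster model on $\mathbb Z^2$. Let $\hat\pi_1(r)$ be the probability of a primal path from the origin to distance $r$. Let $\hat\pi_2(r)$ be the probability of both a primal and a dual such path. Let $\hat\Delta(r)$ be the difference between the probabilities that a central edge is open under wired and free conditions on $\Lambda_r$. Theorem 1.2 of Ref. [13] states that

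$$\hat\pi_1(r)=r^{-1/8+o(1)},\qquad \hat\pi_2(r)=r^{-1/2+o(1)},\qquad \hat\Delta(r)=r^{-1/2+o(1)}.\tag{5}$$

To transfer these laws, we use the classical fact that the Hamiltonian and the transfer matrix share their ground state. Ryan [18] recently used the same fact for the XXZ chain.

*Equal-time identity.* Cut the loops of a uniform open chain at $t=0$. The lower and upper parts pair the sites in noncrossing patterns $a$ and $b$, each with one unpaired site if the length is odd. The operators $e_j=\frac12-2\vec S_j\cdot\vec S_{j+1}$ act on patterns as Temperley–Lieb generators with loop weight 2. Let $\psi$ be the Perron–Frobenius vector of $\sum_je_j$. The law of $(a,b)$ is proportional to $\psi(a)\psi(b)2^{\ell(a,b)}$, where $\ell(a,b)$ counts the closed loops formed by $a$ and $b$.

Let $T(v)$ be the double-row transfer matrix with reflecting ends. Its two loop tiles have weights $1-v,v$ in one row and $v,1-v$ in the other. These matrices commute for all $v$ [19,20]. Flipping one tile at a time gives $T(0)=2$ and $T'(0)=4\sum_je_j+\text{const}$.

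Thus $\psi$ is an eigenvector of $T(1/2)$. That matrix is nonnegative and primitive, so $\psi$ is also its Perron–Frobenius vector. But $T(1/2)$ is the transfer matrix of the critical square-lattice model on a diagonal strip with the same walls. Hence **every event determined by $(a,b)$ has the same probability in the two models**.

*Connection to distance $r$.* One such event is that the center of a strip is connected to its wired walls. In either model, (R1), (R2) and FKG show that its probability is comparable to that of a primal path to a distance of the order of the width. The corresponding probability for the infinite uniform chain therefore satisfies

$$\pi_1(r)=r^{-1/8+o(1)}.\tag{6}$$

*Influence of the boundary.* Write $j\sim j+1$ if these sites lie on the same loop at a given time. This means that columns $j-1$ and $j+1$ are connected, so the event is monotone. Let $\Delta(r)$ be the absolute difference of its probabilities under wired and free conditions on a square of half-side $r$ around the bond.

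On the square lattice, the event says that two diagonal neighbors $x,x'$ of the primal or dual lattice are connected. Let $z$ be a common neighbor, and condition on all edges except $xz$ and $zx'$. The expected number $\mu$ of open edges among these two is $2/3$, $1$ or $4/3$ when the other edges split $\{x,z,x'\}$ into three, two or one classes.

Therefore $3\mu$ minus the conditional probability of $x\leftrightarrow x'$ is an increasing function. It follows that the probability of $j\sim j+1$ differs by at most $C\hat\Delta(cw)$ between wired and free strips of width $w$ centered on the bond. By the equal-time identity, the same holds for the chain.

A wired $w\times2r$ rectangle can be coupled to the wired strip so that they agree between two primal wall-to-wall crossings, one above and one below the center. By (R4), the coupling fails with probability at most $Ce^{-cr/w}$. The free case is dual. Taking $w=r/\log^2r$ gives

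$$\Delta(r)\le r^{-1/2+o(1)}.\tag{7}$$

## IV. Weak alternation and the critical window

For a rectangle $B$, let $D_B$ be the number of bridges on odd columns minus the number on even columns. This is an increasing function. Under any boundary condition on $B$, the density of $\phi_s$ with respect to $\phi_0$ is proportional to $e^{sD_B}$. We now bound the fluctuations of $D_B$ at $s=0$.

Adding a bridge on column $j$ multiplies the weight by 2 if $j\sim j+1$, and by $1/2$ otherwise. The mean bridge density is therefore $\frac14+\frac34\phi_0(j\sim j+1)$. If the sides of $B$ are at most $2^k$, Eq. (7) shows that changing the boundary condition changes the mean of $D_B$ by at most

$$b_k=C2^k\sum_{d\le2^k}\Delta(d)\le2^{(3/2+o(1))k}.\tag{8}$$

Say that $X$ has *size* $\sigma$ if $\mathbb Ee^{\lambda X}\le e^{\lambda^2\sigma^2/2}$ for all $|\lambda|\le1/\sigma$. We use three elementary rules:

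- Sizes add, by Hölder's inequality.
- A centered variable bounded by $b$ has size $b$, by Hoeffding's lemma.
- If each of four variables has size $\sigma$ conditionally on the earlier ones, their sum has size $2\sigma$.

Let $\sigma_k$ be the least size valid for the centered $D_B$, for all boundary conditions and all $B$ with sides at most $2^k$. The bridges are dominated by a Poisson process, so $\sigma_0<\infty$.

Split a rectangle with sides at most $2^{k+1}$ into four rectangles $B_i$ with sides at most $2^k$. Write $D_i=D_{B_i}$, and let $\mathcal F_i$ describe the configuration in $B_1,\dots,B_i$. Then

$$D_B-\mathbb ED_B=\sum_{i=1}^4\big(D_i-\mathbb E[D_i|\mathcal F_{i-1}]\big)+\sum_{i=1}^4\big(\mathbb E[D_i|\mathcal F_{i-1}]-\mathbb ED_i\big).$$

The second sum is centered and bounded by $4b_k$. In the first sum, add and subtract the expectation of $D_i$ given everything outside $B_i$. This shows that each term has conditional size $\sigma_k+b_k$. Hence

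$$\sigma_{k+1}\le2\sigma_k+6b_k,\qquad\text{and so}\qquad\sigma_k\le2^{(3/2+o(1))k}.\tag{9}$$

From now on we fix a small $\varepsilon>0$, let $s\to0$, and put

$$r=s^{-2/3+\varepsilon}.$$

For rectangles with sides $O(r)$, Eq. (9) gives $s\sigma_k\to0$. The density $d\phi_s/d\phi_0$ and its inverse then have bounded moments of every fixed order. For each fixed $m>1$, Hölder's inequality yields

$$\phi_s(E)\le C\phi_0(E)^{1-1/m},\qquad\phi_0(E)\le C\phi_s(E)^{1-1/m},\tag{10}$$

uniformly in the event $E$ and the boundary condition.

Consequently, upper and lower bounds of the form $r^{-\alpha+o(1)}$ pass from $\phi_0$ to $\phi_s$. Also, the dual versions of (R1)–(R4) hold for $\phi_s$ at scales $O(r)$.

## V. Sum rules and edge spin

Consider the operator

$$Y=\sum_{i<j}\big(S_i^xS_j^y-S_i^yS_j^x\big).$$

This Yangian generator is known to commute with the uniform Hamiltonian up to boundary terms [21]. A related observable was used for the $q=4$ model in Ref. [17]. We need the commutator for unequal couplings.

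The terms of $Y$ with exactly one index in $\{k,k+1\}$ involve these sites only through $\vec S_k+\vec S_{k+1}$, so they commute with $\vec S_k\cdot\vec S_{k+1}$. The term with both indices there gives the commutator $-\frac{\mathrm i}2(S_k^z-S_{k+1}^z)$. With $J_j=0$ outside the chain, we obtain

$$[H,Y]=-\frac{\mathrm i}2\sum_j(J_j-J_{j-1})S_j^z.\tag{11}$$

The expectation of Eq. (11) vanishes in any eigenstate. For the odd chain, Eq. (4) turns this into the exact sum rule

$$J'p_0=Jp_{2n}+(J-J')\sum_{0<j<2n}p_j.\tag{12}$$

We shall bound $p_0$ from above and the sum from below.

*Connection from a free wall.* Let $E_r$ be the event that the point $(0,0)$ on column 0 is connected to distance $r$, when column $-1$ is a free wall. We claim that

$$\phi_s(E_r)\le r^{-1+o(1)}\tag{13}$$

for every configuration outside $\Lambda_{2r}$. By Eq. (10) and (R2), it suffices to prove this for the uniform chain on sites $0,\dots,N$, with $N\approx4r$ odd. Both of its walls are free.

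Put $M_x=\sum_{j\le x}S_j^z$. The ground state $\Psi$ is a singlet, so $Y\Psi\perp\Psi$, and Eq. (11) gives

$$Y\Psi=-\frac{\mathrm i}2\int_0^\infty e^{-t(H-E_0)}(S_0^z-S_N^z)\Psi\,dt.$$

On the other hand, $[M_x,Y]=\mathrm i\sum_{i\le x<j}(S_i^xS_j^x+S_i^yS_j^y)$. In a singlet its expectation is $-2\mathrm i\langle M_x^2\rangle$. Comparing the two expressions gives

$$\int_0^\infty\big\langle M_x(t)(S_0^z-S_N^z)\big\rangle\,dt=2\langle M_x^2\rangle.\tag{14}$$

A loop contributes $\pm\frac12$ to $M_x(t)$ if it surrounds the point $(x,t)$, and zero otherwise. Thus $4\langle M_x^2\rangle$ is the expected number $\mathcal N_x$ of loops around $(x,0)$. Let $\Gamma$ be the loop through site 0 at time 0. Then $4\langle M_x(t)S_0^z\rangle$ is the probability that $\Gamma$ surrounds $(x,t)$. The term with $-S_N^z$ is a similar probability, so

$$\int_{-\infty}^\infty\phi_0\big(\Gamma\text{ surrounds }(x,t)\big)\,dt\le4\mathcal N_x.\tag{15}$$

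Take $x=w\approx r/\log^2r$. A loop around $(w,0)$ crosses column $w$ at some height $t>0$, and its diameter is at least $t$. By (R3), the expected number of such loops is $O(1)$ for each dyadic range of $t$ below $w$, and for each later interval of length $w$. By (R4), the contributions decay exponentially in $t/r$. Hence $\mathcal N_w\le C\log^2r$.

A path realizing $E_r$ reaches column $w$ within $\Lambda_r$, except with probability $Ce^{-c\log^2r}$, by (R4). It therefore hits some fixed interval of length $w/8$ on that column with probability at least

$$c\,(w/r)\big[\phi_0(E_r)-Ce^{-c\log^2r}\big].$$

By FKG, requiring also a primal circuit at distance between $w/4$ and $w/2$ from the center of this interval costs a constant factor. The loop $\Gamma$ is the outer boundary of the cluster of $(0,0)$, so it then surrounds the interval. Equation (15) gives $\phi_0(E_r)\le Cr^{-1}\log^6r$, which proves Eq. (13).

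*Length of the strand.* We next show that, uniformly in $n\ge100r$,

$$\sum_{0<j<2n}p_j\ge r^{1/2-o(1)}.\tag{16}$$

The argument adapts Kesten's separation of arms [22]. Its first two steps concern $s=0$ and any large $r$.

**Step 1: a loop with an exposed tip.** Let $\pi_2(\rho)$ be the probability that the loop through a point $y$ leaves the disc of radius $\rho$ around $y$. Assume that $\pi_2(\rho)\ge\rho^{-1/2-o(1)}$, as holds on the square lattice by Eq. (5).

Fix $\eta>0$, on which constants may now depend. There is a scale $\rho\in[r^{1-\eta},r]$ with

$$\pi_2(2\rho)\ge4^{-1/\eta}\pi_2(\rho/2),$$

since otherwise iteration would give $\pi_2(2r)\le C/r$.

Follow the loop from $y$. For $0\le k\le K$, let $\tau_k$ be its first visit to radius $\rho_k=\rho(1+k/K)$. Let $G_y$ be the event that, for some $k<K$, the arc from $\tau_k$ to $\tau_{k+1}$ exists and has diameter at most $\rho/10$.

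If the loop reaches radius $2\rho$ and $G_y$ fails, the annulus with radii $0.9\rho$ and $2.1\rho$ contains $K$ disjoint arcs of diameter at least $\rho/20$. Given the configuration within radius $\rho/2$, this has probability at most $Ce^{-cK}$ by (R3). For a large fixed $K$, therefore,

$$\phi_0(G_y)\ge\pi_2(2\rho)-Ce^{-cK}\pi_2(\rho/2)\ge\tfrac12\pi_2(2\rho)\ge r^{-1/2-o(1)}.\tag{17}$$

On $G_y$, stop exploring at the end of the first such arc. Only this arc enters the ring between radii $\rho_k$ and $\rho_{k+1}$. Consider the disc of radius $\rho/5$ around the tip, intersected with the disc of radius $\rho_{k+1}$ around $y$. The last passage of the curve from the boundary of the small disc to the tip cuts this lens in two. It separates the two places where the ring enters the lens.

A tube arriving along the ring from one direction therefore meets only the primal side of the curve. A tube arriving from the other direction meets only the dual side. Nothing outside radius $\rho_{k+1}$ has been explored, so the two tubes can be continued disjointly in any two directions. By (R1), a primal and a dual path follow them with conditional probability at least $c$.

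**Step 2: the assumption holds for the chain.** Apply Step 1 on the square lattice, in a strip with a free wall and a wired wall at distance $10\rho$ from $y$. Lead the primal tube to the wired wall and the dual tube to the free wall. The point $y$ then lies on the strand. By Eq. (17) and (R2), this has probability at least $r^{-1/2-o(1)}$.

This event is determined by $(a,b)$, so it has the same probability in the uniform chain. There it is at most $C\pi_2(\rho)\le C\pi_2(r^{1-\eta})$, by (R2). Since $\eta$ is arbitrary, the assumption of Step 1 holds for the chain.

**Step 3: attaching the loop to the strand.** In the alternating odd chain, explore the strand from the distant past until it first reaches $t=0$, at a position $X$. One may do this with a finite time cutoff, since all bounds are uniform in it. Suppose that $X\le n$. The other case is the mirror image, with primal and dual exchanged.

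Take $y=(j,10\rho)$ with $X+10\rho\le j\le X+11\rho$. By Eqs. (10) and (17) and (R2), the conditional probability of $G_y$ is at least $r^{-1/2-o(1)}$.

Lead the primal tube of Step 1 to $(X+3\rho,0)$, keeping it to the right of $X+2\rho$. Lead the dual tube disjointly to $(X-3\rho,0)$. Continue each along the lower half-circle of radius $3\rho$ around $(X,0)$.

The explored strand divides the lower half of the strip into two parts. The right part borders only its primal side and the wired wall. The left part borders only its dual side and the free wall. Hence the primal path ends on the primal side of the strand. The dual path ends on the dual side or on the free wall.

The two paths run in disjoint components, so by (R1) both occur with probability at least $c$. They place $y$ on the strand. Summing over $j$ and using time-translation invariance gives $\sum_jp_j\ge\rho\,r^{-1/2-o(1)}$. Since $\rho\ge r^{1-\eta}$ and $\eta$ is arbitrary, Eq. (16) follows.

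*Edge magnetization.* The quantity $p_0$ is the probability that $(0,0)$ is connected to the wired wall. It decreases with $n$, so its limit exists. Let $P_n$ be the probability that $\Lambda_{2r}$ is connected to the wired wall. Since $(J-J')/J'\ge2s$, Eqs. (12), (13) and (16) give

$$s\,r^{1/2-o(1)}\le p_0\le r^{-1+o(1)}P_n.\tag{18}$$

Using $P_n\le1$ and letting $\varepsilon\to0$ proves $m_{\rm edge}=\delta^{2/3+o(1)}$. Comparing the two ends of Eq. (18) also gives

$$P_n\ge s^{3\varepsilon/2+o(1)}\qquad\text{for all }n\ge100r.\tag{19}$$

Hence a region of size $r$ is connected to an arbitrarily distant wall with a probability that is only a small power of $s$. This estimate drives the next two sections.

## VI. Topological quantum phase transition

Each loop separating the primal points $(2i,0)$ and $(2j,0)$ contributes $\pm\frac12$ to the sum in Eq. (2), with a random sign. Other loops contribute zero. The string correlation is therefore the probability that the two points are connected [11].

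Let $\theta(s)$ be the limit, as $R\to\infty$, of the probability that the center of the wired square $\Lambda_R$ is connected to its boundary. It is also the limiting probability of connection to a wall of the even chain. FKG bounds the string correlation below by $\theta^2$. Wiring two disjoint squares around its endpoints bounds its limit above by the same quantity. Thus

$$O_{\rm odd}=\theta(s)^2.\tag{20}$$

Likewise, the even string correlation is a dual connection probability. It is largest at $s=0$, where it tends to zero by Eq. (6). So $O_{\rm even}=0$ for $s\ge0$, and $O_{\rm odd}=0$ at $s=0$.

For the upper bound on $\theta$, Eqs. (6) and (10) and (R2) give

$$\theta(s)\le r^{-1/8+o(1)}.\tag{21}$$

For the lower bound, consider three increasing events in the even chain:

1. The origin is connected to the boundary of $\Lambda_{4r}$.
2. There is a primal circuit in $\Lambda_{4r}\setminus\Lambda_{2r}$.
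3. The square $\Lambda_{2r}$ is connected to the right wall.

Their probabilities are at least $\pi_1(4r)$, $c$ and $P_n$. The last bound holds because inserting a free wall can only lower the probability. Together the three events connect the origin to the wall. FKG and Eq. (19) give

$$\theta(s)\ge r^{-1/8-o(1)}s^{3\varepsilon/2+o(1)}.\tag{22}$$

Letting $\varepsilon\to0$ in Eqs. (21) and (22) yields $\theta(s)=s^{1/12+o(1)}$. By monotonicity, $\theta(s)>0$ for every $s>0$. Consequently $O_{\rm odd}=\delta^{1/6+o(1)}$, and the exponent of the transition is $\beta=1/12$.

## VII. Excitation gap

Take a rectangle $I\times[0,h]$ of fixed shape in the even chain. Let $F$ be the sum of the signs of the loop arcs that cross it from bottom to top. Let $F^-$ be the reflection of $F$ in $t=0$, and $F_t$ its translate by time $t$. Reversibility and the Markov property give

$$g(t):=\mathbb E[F^-F_t]=\langle f|e^{-t(H-E_0)}|f\rangle,\qquad f=\mathbb E[F\,|\,S^z(0)]\,\Psi.\tag{23}$$

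Thus $g$ is log-convex, and $f\perp\Psi$ because $\mathbb EF=0$. Averaging over the signs shows that $g(t)$ is the expected number of pairs of arcs, one in each rectangle, that belong to the same loop. By (R3), $g(0)\le C$.

*Upper bound.* Take $I=[-r,r]$, $h=r$ and $n\ge10r$. By Sec. IV, with probability at least $c$ the rectangle $I\times[-r,2r]$ has a vertical primal crossing in its left half and a vertical dual crossing in its right half. A loop arc runs between them, so $g(r)\ge c$. Since $g(r)\le e^{-\gamma_nr}g(0)$, we obtain

$$\gamma_n\le C/r.\tag{24}$$

*A finite-size criterion.* Let $u(R)$ be the probability of a dual path from $\Lambda_R$ to the boundary of $\Lambda_{2R}$, maximized over boundary conditions on $\Lambda_{3R}$. A dual path of diameter $t$ produces a chain of at least $ct/R$ such crossings in disjoint squares. The number of chains grows at most exponentially with their length.

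There is therefore an absolute constant $u_0>0$ with the following property. If $u(R)\le u_0$, a dual path of diameter $t$ starts in a given square of size $R$ with probability at most $Ce^{-ct/R}$. Wired walls only lower this probability.

Fix $\eta>0$. We claim that, for small $s$, some $R\le s^{-2/3-\eta}$ satisfies $u(R)\le u_0$. Suppose not. We show that dual tubes are then available at all large scales $R$ in this range, with constants independent of $s$, $\varepsilon$ and $\eta$.

First, by (R2), the dual path defining $u(R)$ has probability at least $c$ even under wired conditions. By (R4), it is confined to a horizontal or vertical band of width $R/K$ with probability at most $CKe^{-cK}$. Fix $K$ large and put $h_0=R/(2K)$. A union bound shows that a $4R\times h_0$ rectangle, in either orientation, has a dual crossing in its short direction with probability at least $c$.

Second, apply Eq. (23) to an even chain of half-width $3R$, with $I$ the whole chain and $h=h_0/3$. A dual path spanning the time $h_0$ is enclosed by a loop, so $g(h)\ge c$. Log-convexity gives $g(LR)\ge c(L)$ for every fixed $L$.

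By the Cauchy–Schwarz inequality and (R3), $g(t)^2$ is at most $C$ times the probability that a dual path spans the time interval $[0,t]$. Hence $6R\times LR$ rectangles have vertical dual crossings with probability at least $c(L)$. Monotonicity and (R2) extend this to arbitrary distant boundary conditions.

Third, place the horizontally crossed $h_0\times4R$ rectangles in a row, overlapping by half their width. Join their crossings by vertical crossings of the overlaps, using the second step at scale $h_0/20$. FKG then gives long horizontal dual crossings, and hence dual tubes.

In the odd chain, a dual half-circuit attached to the free wall now occurs with conditional probability at least $c$ at each dyadic scale between $2r$ and $cs^{-2/3-\eta}$. Any one of these disconnects $\Lambda_{2r}$ from the wired wall. For large $n$ this gives $P_n\le Cs^{c\eta}$, which contradicts Eq. (19) once $\varepsilon$ is small enough. The claim follows.

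*Lower bound.* Take this $R$ and fix $n$. Whatever happens outside a time slab of height $t$, the slab contains a primal wall-to-wall crossing except with probability $Cne^{-ct/R}$. Apply this to the slabs $[0,t]$, $[t,2t]$ and $[2t,3t]$.

Loops cannot pass such crossings. The spins at times 0 and $3t$ are then conditionally independent given the bridges. Their conditional laws are determined by the bridges before $t$ and after $2t$, respectively. The middle crossing decouples these two sets of bridges, by the coupling used in (R2). Any two functions of the spins at times 0 and $3t$ therefore have covariance $O(e^{-ct/R})$.

By the Perron–Frobenius theorem, $\Psi$ has no zero component in the $S^z$ basis of the sector with total $S^z=0$. Functions of the spins applied to $\Psi$ thus span this sector, which contains a member of every multiplet. It follows that

$$\gamma_n\ge c/R\ge c\,s^{2/3+\eta}\qquad\text{for every }n.\tag{25}$$

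Since $\varepsilon$ and $\eta$ are arbitrary, Eqs. (24) and (25) give the gap exponent $2/3$. This completes the proof of the theorem.

## VIII. Conclusion

The transition between the two string-ordered phases of the antiferromagnetic bond-alternating spin-1/2 chain has been analyzed through its loop representation. The exponent $\beta=1/12$, previously supported by numerical fits and field theory, has been proved. The gap and the edge magnetization have both been shown to vanish with exponent $2/3$. The proof takes the crossing estimates of Refs. [12,17] and the critical exponents of Ref. [13] as input, and uses no near-critical result for the square lattice.

The $o(1)$ terms do not resolve the predicted logarithmic corrections. Ferromagnetic bonds, for which the present loop weights are not positive, have not been treated. Neither have the entanglement entropy and the fidelity studied in Ref. [5].
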